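\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\cX{{\mathcal X}}
\newcommand\cS{{\mathcal S}}
\newcommand\cP{{\mathcal P}}
\newcommand\eph{e_\varphi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Dissipation of Prandtl layers]
{Instantaneous Dissipation of Monotone Prandtl Layers without Forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q30, 76D10, 76E07, 76F02}
\keywords{Prandtl equation, monotonic velocity field, inviscid limit, anomalous
dissipation, centrifugal instability, complex deformation.}

\begin{abstract}
The Prandtl equation is well posed for monotone data. We show that its solution
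need not predict even the kinetic energy of the boundary layer to leading order,
although no force acts on the fluid. In a circular pipe, consider any monotone
swirl layer of thickness $\sqrt\nu$ which is analytic near one point. For all
small $\nu$, an $O(\nu^\infty)$ perturbation of the initial datum produces a
Navier--Stokes solution which dissipates an amount $c\sqrt\nu$ of energy in a
vanishing time. On a time interval independent of $\nu$, the Prandtl solution
then gives either the wrong mean velocity profile or the wrong angular momentum
loss to the wall. Applied to profiles of thickness one, the same theorem gives
dissipation of order one for the unforced equations, from data converging in
$C^\infty$, on the optimal time scale $\log(1/\nu)$ for perturbations of
polynomial size. The proof follows a centrifugal instability at the viscous
wavelength up to an amplitude independent of $\nu$. Its secondary instabilities
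are controlled by a complex deformation which degenerates at the edges of the wave.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s1}

The purpose of Prandtl's boundary layer theory is to compute the velocity profile,
the friction and the energy loss of a slightly viscous flow near a wall. We test
these predictions for the unforced Navier--Stokes equations
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \operatorname{div}u=0,\\
u|_{\partial\Omega}=0,\qquad u|_{t=0}=u_0,
\end{array}\right.
\end{equation}
in the periodic pipe $\Omega=\{x_1^2+x_2^2<1\}\times(\RR/2\pi\ZZ)$. Let
$(r,\varphi,z)$ be cylindrical coordinates, and put $s=(1-r^2)/2$, which to first
order is the distance to the wall. The rigid rotation $r\eph$ is a steady Euler
flow with slip velocity one and constant pressure on the wall. Its boundary layer
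is governed by the two-dimensional Prandtl equation with uniform outflow. For a
datum $G(Y)$ which does not depend on the tangential variable, the solution is the
shear flow
\begin{equation}\label{heat}
\partial_tu^s=\partial_Y^2u^s,\qquad u^s|_{Y=0}=0,\qquad
\lim_{Y\to\infty}u^s=1,\qquad u^s|_{t=0}=G,
\end{equation}
and the theory predicts that $u$ is close to
\begin{equation}\label{uP}
u^P(t)=r\,u^s\big(t,s/\sqrt\nu\big)\,\eph .
\end{equation}

When $G$ is monotone, the Prandtl equation itself is well understood. Oleinik
proved local well-posedness, see \cite{OS}. Alexandre, Wang, Xu and Yang
\cite{AWXY} established existence, uniqueness and stability in Sobolev spaces
around the flows \eqref{heat} by energy estimates, and an independent energy method
is due to Masmoudi and Wong \cite{MW}. For the global theory we refer to
\cite{JLY}. The other problem raised at the beginning of \cite{AWXY} is whether
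such solutions describe the Navier--Stokes flow.

The answer is positive for a short time if the data are analytic \cite{SC}, if the
vorticity vanishes near the wall \cite{Mae}, or for Gevrey perturbations of concave
shear layers \cite{GMM}. For Sobolev perturbations, Grenier \cite{Gre} showed that
the remainder can reach the size $\nu^{1/4}$. The closest earlier result is that of
Grenier and Nguyen \cite{GN}. For a particular analytic layer in two dimensions,
they construct solutions with initial perturbation and force of size $\nu^N$ whose
distance to the layer in $L^\infty$ is of order one at a time
$O(\sqrt\nu\log(1/\nu))$. These theorems describe one vanishing instant. They do
not exclude that the excursion is reversed, or that it leaves no trace in averaged
quantities. Thus they leave open whether Prandtl's solution is correct in the mean
at positive times.

We show that it is not, by proving that the instability causes an irreversible loss
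of energy of the same order as the energy defect of the whole layer. It is natural
to allow a general thickness. Let
\[
H=\nu^\alpha,\quad 0\le\alpha<\tfrac23,\qquad \bar u_0=r\,G(s/H)\,\eph .
\]
Put $\Gamma_*(Y)=G(Y)$ if $\alpha>0$, and $\Gamma_*(Y)=(1-2Y)G(Y)$ if $\alpha=0$.
We assume:
\begin{quote}
{\bf (A)} $G\in C^\infty([0,\infty))$, $G(0)=0$, and $G,G'$ are bounded. There is
$Y_0>0$, with $Y_0<1/2$ if $\alpha=0$, such that $G$ is real analytic near $Y_0$
and $\Gamma_*(Y_0)\Gamma_*'(Y_0)>0$.
\end{quote}
The inequality is Rayleigh's criterion for centrifugal instability \cite{Ray}.
Our main result is the following.

\begin{theo}\label{main}
Assume {\rm(A)}. There is $c_0>0$, depending only on $\alpha$ and $G$, with the
following property. For every integer $N\ge1$ there are $C_N,\nu_N>0$ such that,
for every $0<\nu<\nu_N$, there is a divergence-free axisymmetric field
$\tilde u_0^\nu\in C_c^\infty(\Omega)$ with
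\[
\|\tilde u_0^\nu\|_{C^N}\le\nu^N,
\]
for which \eqref{NS} with $u_0=\bar u_0+\tilde u_0^\nu$ has a strong solution
$u^\nu$ on $[0,t_\nu]$, where $t_\nu=C_NH^{1/2}\log(1/\nu)$, and
\begin{equation}\label{diss}
\nu\int_0^{t_\nu}\|\nabla u^\nu\|_{L^2}^2\,dt\ \ge\ c_0H .
\end{equation}
\end{theo}

For $\alpha=1/2$ this is a statement about Prandtl's layer. Let
$\mathcal M(u)=\int_\Omega u\cdot r\eph\,dx$ be the angular momentum, which changes
only through the friction on the wall. Let $\langle\cdot\rangle$ denote the average
in $(\varphi,z)$, regarded as a function of $Y=s/\sqrt\nu$.

\begin{coro}\label{cor1}
Let $G$ be smooth, with $G(0)=0$, $G'>0$, $G(\infty)=1$ and
$G''\in L^1(\RR_+)$, and let $G$ be real analytic near some point $Y_0>0$. There
are $c,T_0>0$ such that the following holds for every $N\ge1$ and all small $\nu$.
Every Leray--Hopf solution with the datum $u^P(0)+\tilde u_0^\nu$ of
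Theorem \ref{main} satisfies, for all $t\in[t_\nu,T_0]$, where
$t_\nu=C_N\nu^{1/4}\log(1/\nu)$,
\begin{gather}
\tfrac12\|u^\nu(t)\|_{L^2}^2\le\tfrac12\|u^P(t)\|_{L^2}^2-c\sqrt\nu,\qquad
\|u^\nu(t)-u^P(t)\|_{L^1}\ge c\sqrt\nu,\label{c1}\\
\frac{\mathcal M(u^P(t))-\mathcal M(u^\nu(t))}{\sqrt\nu}
+4\pi^2\int_0^{\frac1{2\sqrt\nu}}(1-u^s)\,
\big\langle ru^\nu_\varphi-ru^P_\varphi\big\rangle\,dY\ \ge\ c.\label{c2}
\end{gather}
\end{coro}

In \eqref{c1}, $\sqrt\nu$ is the order of the entire boundary layer correction.
By \eqref{c2}, at each such time either the angular momentum lost to the wall
differs from Prandtl's value at leading order, or the mean profile does, even when
it is tested against one fixed smooth function.

For $\alpha=0$ the theorem concerns dissipation in the bulk.

\begin{coro}\label{cor2}
Let $\bar u_0=rG(s)\eph$, where $G\not\equiv0$ is real analytic on $[0,1/2]$ and
$G(0)=0$. There are $c_0,c_1,C>0$ such that, for every $N\ge1$, the following hold.

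(1) For all small $\nu$ there is a datum with $\|u_0-\bar u_0\|_{C^N}\le\nu^N$
whose solution satisfies
$\nu\int_0^{CN\log(1/\nu)}\|\nabla u^\nu\|_{L^2}^2\,dt\ge c_0$.

(2) For any data with $\|u_0-\bar u_0\|_{C^N}\le\nu^N$, all Leray--Hopf solutions
satisfy $\nu\int_0^{c_1N\log(1/\nu)}\|\nabla u^\nu\|_{L^2}^2\,dt\to0$ as $\nu\to0$.
\end{coro}

Dissipation of order one on a fixed time interval is known for suitable
$\nu$-dependent forces \cite{BDL}, and lower bounds for unforced flows whose data
have growing norms are given in \cite{JY}. We do not know an earlier example of
dissipation of order one in logarithmic time for unforced flows with uniformly
smooth data.

\begin{rema}
Since $c_0$ does not depend on $N$, we may let $N\to\infty$ slowly as $\nu\to0$.
Then $\tilde u_0^\nu=O(\nu^\infty)$ in every $C^m$, and
$t_\nu\le H^{1/2}\log^2(1/\nu)$.
\end{rema}

\begin{rema}
The results have the following limits. As in \cite{Gre,GN}, the data depend on
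$\nu$, and the mechanism used here is three-dimensional and needs a curved wall.
We do not decide which term in \eqref{c2} is responsible for the inequality. We
also do not disprove the inviscid limit in $L^2$ on a fixed time interval, for
which see \cite{Kato,VY}.
\end{rema}

Let us describe the method. A wave whose length is comparable to $H$ dissipates
almost nothing while it grows. We therefore use a centrifugal wave whose axial
wavelength $\mu H$, with $\mu\approx\nu^{(2-3\alpha)/4}$, is so short that viscosity
consumes a fixed fraction of its growth. Short centrifugal waves are classical
\cite{Bay}, and this wavelength is that of the formal theory of Hall and Lakin
\cite{HL}. Waves amplified by a swirling shear also appear in OpenAI's forced
blow-up construction, see \cite{LR}, where the error is put into the force. Here no
force is available.

To obtain \eqref{diss}, the wave must reach an amplitude $\delta$ independent of
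$\mu$. It then consists of thin radial jets, whose own instabilities amplify errors
by $e^{C\delta/\mu}$. No finite-order expansion survives this, so analyticity is
needed, as it is in \cite{GN}. On the other hand, the initial perturbation can be
small only if the wave is confined to the unstable region, which an analytic
amplitude cannot achieve. We use analyticity along the contours $Y+\zeta\chi(Y)$,
where $\chi$ has compact support, and we measure the wave with the weight
$\chi+\mu$. The derivative $\chi\partial_Y$ is then controlled by Cauchy estimates in
$\zeta$, and $\mu\partial_Y$ by viscosity. Such contours are borrowed from the
theory of resonances \cite{Hun}, and our Fourier norms are modelled on those of
Duchon and Robert \cite{DR}.

Section \ref{s2} contains the scaling, the laminar flow and the function spaces.
The linearized problem is solved in Section \ref{s3} and the nonlinear one in
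Section \ref{s4}. In Section \ref{s5} we pass to an exact solution of \eqref{NS} and
prove the results above. Two technical lemmas are proved in Section \ref{s6}.

\section{Preliminary}\label{s2}

The parameters are chosen in the order $d,\delta,N,\nu$. Constants $C$ depend only
on $\alpha$ and $G$ unless otherwise stated, except that the exponent in a factor
$\nu^{-C}$ may depend on $d,\delta,N$. The symbol $o(1)$ refers to $\nu\to0$ with
the other parameters fixed.

\subsection{The scaled equations}

Away from the axis, we write an axisymmetric divergence-free field as
\begin{equation}\label{psi}
u_r=-\psi_z/r,\qquad u_\varphi=\Gamma/r,\qquad u_z=-\psi_s .
\end{equation}
With $q=r^{-1}(\partial_zu_r-\partial_ru_z)=-(r^{-2}\psi_{zz}+\psi_{ss})$, the
azimuthal components of the momentum and vorticity equations are
\begin{equation}\label{axi}
\begin{aligned}
\Gamma_t+\psi_z\Gamma_s-\psi_s\Gamma_z&=\nu(\partial_z^2+r^2\partial_s^2)\Gamma,\\
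q_t+\psi_zq_s-\psi_sq_z&=r^{-4}\partial_z(\Gamma^2)
+\nu(\partial_z^2+r^2\partial_s^2-4\partial_s)q .
\end{aligned}
\end{equation}
By reflection we may assume $\Gamma_*(Y_0)>0$. Let $R_0=1$ if $\alpha>0$ and
$R_0=1-2Y_0$ if $\alpha=0$, and set
\[
g_0=\frac{2\Gamma_*(Y_0)}{R_0^2},\quad h_0=\Gamma_*'(Y_0),\quad
\Lambda=\sqrt{g_0h_0R_0},\quad \kappa_0=\frac\Lambda4,\quad \lambda=\frac{2\Lambda}3 .
\]
Let $k$ be the integer part of $(\kappa_0\nu^{-1}H^{-1/2})^{1/2}$, and
\[
\kappa=\nu k^2H^{1/2},\qquad \mu=\frac1{kH},\qquad
T=\frac{2N+2}{\lambda}\log\frac1\nu .
\]
Then $\kappa\to\kappa_0$, and $\mu$ is comparable to $\nu^{(2-3\alpha)/4}$. We put
\begin{equation}\label{scale}
s=HY,\qquad z=Z/k,\qquad t=H^{1/2}(\tau+T),\qquad \psi=H^{1/2}k^{-1}\Psi,
\end{equation}
with $-T\le\tau\le0$. Thus $C_N=(2N+2)/\lambda$. Write $R=r^2=1-2HY$,
$D=\mu\partial_Y$ and $\{\Psi,f\}=\Psi_Zf_Y-\Psi_Yf_Z$. Then $q=-H^{1/2}kQ$, and
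\eqref{axi} becomes
\begin{equation}\label{scaled}
\begin{aligned}
\Gamma_\tau+\{\Psi,\Gamma\}&=\kappa(\partial_Z^2+RD^2)\Gamma,\\
Q_\tau+\{\Psi,Q\}&=-R^{-2}\partial_Z(\Gamma^2)+\kappa(\partial_Z^2+RD^2-4H\mu D)Q,\\
Q&=R^{-1}\Psi_{ZZ}+D^2\Psi .
\end{aligned}
\end{equation}
The datum $\bar u_0$ corresponds to $\Psi=0$ and $\Gamma=\Gamma_0:=RG$. The local
growth rate of the first harmonic will be
\[
\varrho(Y)=\sqrt{2\Gamma_0\Gamma_0'/R}-\kappa,\qquad \varrho(Y_0)\to\tfrac34\Lambda .
\]
Fix $0<d_0<\min(1,Y_0/2)$ such that, for small $\nu$, on the complex disc
$|Y-Y_0|<2d_0$ the functions $\Gamma_0,\Gamma_0',R,\varrho$ are holomorphic and
bounded, the first three have real parts bounded below by a positive constant, and
\begin{equation}\label{rate}
\re\varrho\ge\tfrac7{10}\Lambda>\lambda .
\end{equation}

\subsection{Properties of the laminar flow}

Let $\bar u$ be the purely azimuthal solution of \eqref{NS} with datum $\bar u_0$,
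and $\bar\Gamma=r\bar u_\varphi$. Near $Y_0$ we replace $\bar\Gamma$ by
\[
\Gamma^b=\sum_{0\le n\le1/\mu}\gamma_n,\qquad
\gamma_n=\frac{(\kappa\mu^2(\tau+T))^n}{n!}\,(R\partial_Y^2)^n\Gamma_0 .
\]

\begin{lemm}\label{lam}
We have $|\bar u_\varphi/r|\le C$ and $|\nabla\bar u|\le C/H$ for all $t\ge0$. For
$-T\le\tau\le0$ and small $\nu$,
\begin{equation}\label{gn}
|\gamma_n|\le C(C\mu T)^n\qquad\text{for } n\le1/\mu,\quad Y\in\mathbb C,\quad
|Y-Y_0|\le\tfrac32d_0,
\end{equation}
and, for real $Y$ with $|Y-Y_0|\le d_0/4$,
\begin{equation}\label{close}
|\bar\Gamma-\Gamma^b|+|\partial_Y(\bar\Gamma-\Gamma^b)|\le\nu^{-C}e^{-d_0/(2\mu)} .
\end{equation}
\end{lemm}

\begin{proof}
The function $\omega_*=\bar u_\varphi/r$ solves
$\partial_t\omega_*=\nu(r^2\partial_s^2-4\partial_s)\omega_*$, the radial heat
equation in the unit ball of $\RR^4$, with the Dirichlet condition. Constants and
$s$ are supersolutions, so $|\omega_*|\le C\min(1,s/H)$. Hence
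$|\partial_s\omega_*|\le C/H$ on the wall. Since $\partial_s\omega_*$ solves the
radial heat equation in $\RR^6$, this bound holds everywhere.

By $n$ applications of Cauchy's estimate on discs whose radii differ by $d_0/(2n)$,
we have $|(R\partial_Y^2)^n\Gamma_0|\le C(Cn^2)^n$. Therefore
$|\gamma_n|\le C(C\mu^2Tn)^n$, which gives \eqref{gn}. The expression
$(\partial_\tau-\kappa RD^2)\Gamma^b$ equals $-\kappa RD^2$ applied to the last
term of the sum. It is thus bounded by $e^{-1/\mu}$ on $|Y-Y_0|\le d_0$. On this
real interval $\bar\Gamma-\Gamma^b$ is bounded and vanishes at $\tau=-T$. We compare
it with the supersolution
\[
Ce^{(\kappa+1)(\tau+T)}\big(e^{(Y-Y_0-d_0)/\mu}+e^{-(Y-Y_0+d_0)/\mu}+e^{-1/\mu}\big).
\]
This gives the bound in \eqref{close} for the difference on $|Y-Y_0|\le d_0/2$. The
derivative is bounded by the interior gradient estimate for parabolic equations with
zero initial data, in the variables $(\tau,Y/\mu)$.
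\end{proof}

\subsection{Weighted spaces on deformed contours}

Let $0<d\le d_0/24$ be small, assume $\mu\le d$, and put
\[
X=\frac{Y-Y_0}d,\qquad y=\frac{Y-Y_0}\mu .
\]
Let $\omega(X)=\exp(-1/(1-X^2))$ for $|X|<1$, and $\omega=0$ otherwise. Define
\[
\chi(Y)=d^2\omega(X),\qquad m(Y)=\chi(Y)+\mu .
\]
We take $d$ so small that $|\chi'|\le1/6$. For real $|\zeta|<1$, the map
$Y\mapsto Y+\zeta\chi(Y)$ is a diffeomorphism of $\RR$ which fixes every point with
$|X|\ge1$.

For a function of the form
\[
\Phi(\tau,y,Z,\zeta)=\sum_{j\in\ZZ}\sum_{l\ge0}\int_\RR
\hat\Phi(\tau,\xi,j,l)\,e^{i\xi y+ijZ}\zeta^l\,d\xi,
\]
with $\hat\Phi$ continuous in $\tau$, we define
\[
|\Phi|_{p,\gamma}=\sum_{j,l}\int_\RR\ \sup_{-T\le\tau\le0}
\Big(e^{-\gamma\tau+l\,b(\tau)}(1+|\xi|+|j|+l)^p|\hat\Phi|\Big)d\xi,
\qquad b(\tau)=1-e^{\lambda\tau},
\]
and
\[
\|\Phi\|_{p,\gamma}=|\Phi|_{p,\gamma}+|e_+\Phi|_{p,\gamma}+|e_-\Phi|_{p,\gamma},
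\qquad e_\pm=\exp\big(d(\pm y-2d/\mu)\big).
\]
The weights in $|\cdot|_{p,\gamma}$ are submultiplicative, so
\begin{equation}\label{alg}
\|\Phi_1\Phi_2\|_{p,\gamma_1+\gamma_2}\le|\Phi_1|_{p,\gamma_1}\|\Phi_2\|_{p,\gamma_2},
\qquad
\|\nabla_{y,Z,\zeta}\Phi\|_{p-1,\gamma}\le C\|\Phi\|_{p,\gamma}.
\end{equation}
For a coefficient $c=c_\infty(\tau)+c_1$, with $c_1$ of the above form, we write
$[c]_p=\sup|c_\infty|+|c_1|_{p,0}$. Multiplication by $c$ has norm at most $[c]_p$.

Suppose that $\Phi$ is supported in $|X|\le5$, is holomorphic in $|\zeta|<3$, and is
a trigonometric polynomial of degree at most one in $Z$. Then
\begin{equation}\label{smooth}
|\Phi|_{p,\gamma}\le C_p\sup_{\tau,Z,\,|\zeta|<3}e^{-\gamma\tau}\|\Phi\|_{C^{p+2}_X}.
\end{equation}
Indeed, the frequency dual to $X$ is $\Xi=d\xi/\mu$, and $|\xi|\le|\Xi|$. The Fourier
transform in $X$ of the $l$-th Taylor coefficient is bounded by
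$C3^{-l}(1+|\Xi|)^{-p-2}\|\Phi\|_{C_X^{p+2}}$, and $e^{b}\le e<3$.

To a real function $f(\tau,Y,Z)$ we associate, for real $|\zeta|<1$,
\[
\tilde f(\tau,y,Z,\zeta)=\frac{f(\tau,Y+\zeta\chi(Y),Z)}{m(Y)},\qquad Y=Y_0+\mu y .
\]
Let $\cX_{p,\gamma}$ be the Banach space of those $f$ for which $\tilde f$ is the
restriction of a function with finite norm $\|\cdot\|_{p,\gamma}$. We write
$\|f\|_{p,\gamma}$ for that norm. Taking $\zeta=0$, we see that
\begin{equation}\label{pt}
|D^i\partial_Z^{i'}f|\le C_p\|f\|_{p,\gamma}\,e^{\gamma\tau}
\min\big(1,e^{-d^2(|X|-2)/\mu}\big),\qquad i+i'\le p .
\end{equation}

The chain rule gives, at each fixed real $\zeta$,
\begin{equation}\label{Dt}
\widetilde{Df}=\tilde D\tilde f,\qquad
\tilde D=(1+\zeta\chi')^{-1}(\partial_y+\beta),\qquad \beta=\mu\chi'/m .
\end{equation}
It also gives $\partial_\zeta\tilde f=(\chi/m)\,f_Y(\tau,Y+\zeta\chi,Z)$. Adding this
to \eqref{Dt} and using $\chi+\mu=m$, we obtain
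\begin{equation}\label{key}
f_Y(\tau,Y+\zeta\chi(Y),Z)=(\partial_\zeta+\tilde D)\tilde f .
\end{equation}
This is the identity on which the construction rests: it expresses the slow
derivative $\partial_Y=\mu^{-1}\partial_y$ without any factor $\mu^{-1}$.

Finally, we extend the coefficients to the whole line. Fix $\varpi_1\in C_c^\infty(-5,5)$
with $0\le\varpi_1\le1$ and $\varpi_1=1$ on $[-4,4]$, and let
$\sigma(Y)=Y_0+dX\varpi_1(X)$. In Sections \ref{s3} and \ref{s4}, the coefficients
\[
R,\qquad g=2\Gamma^b/R^2,\qquad h=\partial_Y\Gamma^b
\]
and the powers of $R$ are evaluated at $\sigma(Y)$. This changes nothing where
$|X|\le4$. For such a coefficient $c$ we have $\widetilde{cf}=c^\flat\tilde f$, where
$c^\flat=c(\tau,\sigma(Y)+\zeta\chi(Y))$.

\begin{lemm}\label{coef}
For each $p$, each of the functions
\[
(R^{n})^\flat-R_0^{n}\ \ (n=1,-1,-2),\quad g^\flat-g_0,\quad h^\flat-h_0,\quad
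(1+\zeta\chi')^{-1}-1,\quad\beta,\quad m
\]
has norm $[\,\cdot\,]_p$ at most $C_pd+o(1)$.
\end{lemm}

The proof is given in Section \ref{s6}.

\section{Well-posedness of the linearized problem}\label{s3}

We look for solutions of \eqref{scaled} with $\Gamma=\Gamma^b+\theta$ and $Q=V_Z$,
where $V$ and $\theta$ are even and $2\pi$-periodic in $Z$, and $V$ has zero mean in
$Z$. All pairs $w=(V,\theta)$ below, including source terms, have these properties.
Let $\Pi$ remove the mean in $Z$, and let $\partial_Z^{-1}$ be the primitive with zero
mean. The odd function $\Psi$ is determined from $V$ by
\begin{equation}\label{ell}
R^{-1}\Psi_{ZZ}+D^2\Psi=V_Z,\qquad Y\in\RR .
\end{equation}
We drop the exponentially small error in the heat equation for $\Gamma^b$, and use
$\{\Psi,V_Z\}=\partial_Z\{\Psi,V\}-\{\Psi_Z,V\}$. This leads to the problem
\begin{equation}\label{model}
\partial_\tau w=Lw+B(w,w),\qquad Y\in\RR,\quad -T\le\tau\le0,
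\end{equation}
where
\[
Lw=\begin{pmatrix}\kappa(\partial_Z^2+RD^2-4H\mu D)V-g\Pi\theta\\[1mm]
\kappa(\partial_Z^2+RD^2)\theta-h\Psi_Z\end{pmatrix}
\]
and, for $w'=(V',\theta')$,
\[
B(w,w')=\begin{pmatrix}-R^{-2}\Pi(\theta\theta')-\Pi\{\Psi,V'\}
+\partial_Z^{-1}\{\Psi_Z,V'\}\\[1mm] -\{\Psi,\theta'\}\end{pmatrix}.
\]

\begin{prop}\label{lin}
If $d$ is small enough, then the following hold for all small $\nu$.

(1) For $p\in\{6,7\}$ and $V\in\cX_{p,\gamma}$, the decaying solution of
\eqref{ell} satisfies $\|\Psi\|_{p,\gamma}+\|\Psi_Z\|_{p,\gamma}\le C\|V\|_{p,\gamma}$.

(2) For $F=F_1+F_2$ with $F_1\in\cX_{6,2\lambda}$ and $F_2\in\cX_{5,3\lambda}$, the
problem $\partial_\tau w=Lw+F$, $w|_{\tau=-T}=0$, has a unique solution
$w=\cS F\in\cX_{6,2\lambda}$, and
\begin{equation}\label{linest}
\|w\|_{6,2\lambda}\le C\big(\|F_1\|_{6,2\lambda}+\|F_2\|_{5,3\lambda}\big).
\end{equation}
\end{prop}

\begin{proof}
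We first solve the transformed equations, in which $D$ is replaced by $\tilde D$ and
each coefficient $c$ by $c^\flat$. We then show that the result is the transform of a
single function.

\smallskip\noindent{\it Step 1. Constant coefficients.}
Replace $\kappa,R,g,h,\tilde D,H\mu$ by $\kappa_0,R_0,g_0,h_0,\partial_y,0$. For
$j\ne0$, equation \eqref{ell} then says that $\Psi_Z$ is obtained from $V$ by the
multiplier $R_0j^2/(j^2+R_0\xi^2)$. In the unknowns
$(\sqrt{h_0R_0}\,V,\sqrt{g_0}\,\theta)$, the resulting operator $L_0$ has the symbol
\[
-\kappa_0(j^2+R_0\xi^2)I-\Lambda\begin{pmatrix}0&1\\
\dfrac{j^2}{j^2+R_0\xi^2}&0\end{pmatrix},
\]
where the last matrix is absent for $j=0$. The symbols are holomorphic in
$|\im\xi|<1$. Conjugation by $e_\pm$ replaces $\xi$ by $\xi\pm id$, so it is enough to
bound them in $|\im\xi|\le d$. There the last matrix has norm at most $(1-d^2)^{-1}$.
For small $d$, the symbol of $e^{\tau L_0}$, $\tau\ge0$, is therefore bounded by
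$Ce^{(2\lambda-\mathfrak q)\tau}$, with
\[
\mathfrak q=\tfrac14\Lambda+\kappa_0\big(j^2+R_0(\re\xi)^2\big)
\ge c\big(1+j^2+(\re\xi)^2\big).
\]
Let $\cS_0$ be the Duhamel operator of $L_0$. Since $b$ is decreasing and
$b'=-\lambda e^{\lambda\tau}$, we have
\begin{gather*}
\int_{-T}^\tau e^{-\mathfrak q(\tau-\tau')}e^{-l(b(\tau')-b(\tau))}\,d\tau'
\le\frac1{\mathfrak q},\\
\int_{-T}^\tau e^{-\mathfrak q(\tau-\tau')}e^{-l(b(\tau')-b(\tau))}e^{\lambda\tau'}d\tau'
\le\min\Big(\frac1{\mathfrak q},\frac1{\lambda l}\Big)\le\frac C{1+|\re\xi|+|j|+l}.
\end{gather*}
We apply these bounds at each frequency. With $J=1-\partial_y^2-\partial_Z^2$, they give
\begin{equation}\label{S0}
\|\cS_0\Phi\|_{6,2\lambda}\le C\|J^{-1}\Phi\|_{6,2\lambda},\qquad
\|\cS_0\Phi\|_{6,2\lambda}\le C\|\Phi\|_{5,3\lambda}.
\end{equation}

\smallskip\noindent{\it Step 2. Variable coefficients.}
Let $c$ be a coefficient independent of $Z$, and let $\partial$ be a derivative of
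order at most two in $(y,Z)$. From
$1+j^2+\xi'^2\le C(1+|\xi-\xi'|)^2(1+j^2+\xi^2)$ we get
\begin{equation}\label{peetre}
\|J^{-1}(c\,\partial\Phi)\|_{p,\gamma}\le C_p[c]_{p+2}\|\Phi\|_{p,\gamma}.
\end{equation}
By Lemma \ref{coef}, the transformed operator in \eqref{ell} is $E_0+E_1$, where
$E_0=R_0^{-1}\partial_Z^2+\partial_y^2$ and $E_1$ is a sum of such terms with
$[c]_{p+2}\le Cd+o(1)$. On functions with zero mean in $Z$, the operator $E_0^{-1}J$ is
bounded. Hence
\[
\tilde\Psi_Z=(I+E_0^{-1}E_1)^{-1}E_0^{-1}\partial_Z^2\tilde V
\]
is defined by a Neumann series. This operator differs from $E_0^{-1}\partial_Z^2$ by
$Cd+o(1)$ in norm, and the estimate in (1) follows.

Consequently the transform of $L$ is $L_0+L_1$, with
$\|J^{-1}L_1\Phi\|_{6,2\lambda}\le(Cd+o(1))\|\Phi\|_{6,2\lambda}$. By \eqref{S0},
$\cS_0L_1$ has norm at most $1/2$ when $d$ and $\nu$ are small. Thus
$\Phi=(I-\cS_0L_1)^{-1}\cS_0\tilde F$ solves the transformed problem and satisfies
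\eqref{linest}.

\smallskip\noindent{\it Step 3. Return to real functions.}
For real $|\zeta|<1$, define $w_\zeta$ by
\[
w_\zeta(\tau,Y+\zeta\chi(Y),Z)=m(Y)\,\Phi(\tau,y,Z,\zeta),
\]
and define $\Psi_\zeta$ in the same way. By \eqref{Dt}, these functions solve the original
linear problem, with the same source $F$ for every $\zeta$. They decay exponentially in $Y$,
together with their derivatives of order at most six. Testing \eqref{ell} with $\bar\Psi$
gives $\|\Psi_Z\|_{L^2}\le C\|V\|_{L^2}$. The $L^2$ energy estimate then shows that the
original problem has at most one such solution. Hence $w_\zeta$ is real and independent of
$\zeta$, and $\Phi=\tilde w_0$. The same argument applies to \eqref{ell} alone.
\end{proof}

From now on $d$ is fixed.

\section{Iteration scheme for the nonlinear problem}\label{s4}

\subsection{The zero-th order approximation}

Let $A(Y)=\omega(X)^2$. Denote by $\cP$ the class of finite sums of terms
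\begin{equation}\label{class}
c(Y)\,A^{(i)}(Y)\,\tau^nT^{n'}e^{\varrho(Y)\tau},
\end{equation}
where $c$ is real on the real axis, and is holomorphic and bounded, uniformly in $\nu$, on a
neighborhood of $|Y-Y_0|\le d_0$ independent of $\nu$. This class is stable under
$\partial_Y$ and $\partial_\tau$. The following lemma is proved in Section \ref{s6}.

\begin{lemm}\label{flat}
If $f$ is a term \eqref{class}, then $\|f\cos Z\|_{p,\lambda}\le C'T^{n'}$, where $C'$
depends on $p,d,i,n$ and the bound for $c$, but not on $\nu$ or $N$.
\end{lemm}

\begin{lemm}\label{wkb}
There is a constant $C_1$, independent of $N$, such that for small $\nu$ there is a smooth
pair $w^0=(V^0,\theta^0)$ with
\begin{equation}\label{w0}
\|w^0\|_{7,\lambda}\le C_1,\qquad \|(\partial_\tau-L)w^0\|_{6,2\lambda}=o(1),\qquad
\|\theta^0-Ae^{\varrho\tau}\cos Z\|_{7,\lambda}=o(1).
\end{equation}
The functions $V^0,\theta^0$ and the corresponding $\Psi^0$ are supported in $|X|\le1$.
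At $\tau=-T$, each of their derivatives in $(Y,Z)$ is $O(e^{-\lambda T})$.
\end{lemm}

\begin{proof}
We take
\[
\Psi^0=f\sin Z,\qquad \theta^0=\vartheta\cos Z,\qquad V^0=(f/R-D^2f)\cos Z,
\]
so that \eqref{ell} holds exactly. Let $M$ be a large integer, and replace $\Gamma^b$ for the
moment by $\gamma_0+\dots+\gamma_M$. The equation $\partial_\tau w^0=Lw^0$ then takes the form
\begin{equation}\label{ode}
\Big(\partial_\tau+\kappa+\begin{pmatrix}0&2\Gamma_0/R\\ \Gamma_0'&0\end{pmatrix}\Big)
\begin{pmatrix}f\\ \vartheta\end{pmatrix}
=\mu^2\mathcal K\begin{pmatrix}f\\ \vartheta\end{pmatrix}.
\end{equation}
Here $\mathcal K$ is a differential operator in $(\tau,Y)$ which preserves $\cP^2$, since its
coefficients are polynomials in $\tau$ and $T$ with bounded holomorphic coefficients.

The matrix has the eigenvalues $\mp(\varrho+\kappa)$, which are bounded away from zero. After
diagonalization and division by $e^{\varrho\tau}$, the left side of \eqref{ode} acts as
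$\partial_\tau$ on one component and as $\partial_\tau+2(\varrho+\kappa)$ on the other. Both
operators have right inverses on polynomials in $\tau$. We start from the homogeneous solution
\[
\vartheta_0=Ae^{\varrho\tau},\qquad f_0=-(\varrho+\kappa)\vartheta_0/\Gamma_0',
\]
and solve successively for $(f_i,\vartheta_i)\in\cP^2$, with right side
$\mathcal K(f_{i-1},\vartheta_{i-1})$. Let
$(f,\vartheta)=\sum_{i\le M}\mu^{2i}(f_i,\vartheta_i)$.

By Lemma \ref{flat}, the term $i=0$ has norm bounded independently of $N$ and $M$, and the
other terms are $o(1)$. The error in \eqref{ode} is $\mu^{2M+2}$ times an element of $\cP^2$.
By \eqref{gn} and \eqref{smooth}, restoring the omitted part of $\Gamma^b$ adds an error
$O((\mu T)^{M+1})$. Hence $\|(\partial_\tau-L)w^0\|_{6,\lambda}\le\mu^M$ for small $\nu$.
Passing from the index $\lambda$ to $2\lambda$ costs a factor $e^{\lambda T}=\nu^{-2N-2}$, so
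\eqref{w0} holds if $M$ is large in terms of $N$. The last assertion follows from
\eqref{rate}, since the gap $\re\varrho-\lambda$ absorbs all powers of $T$.
\end{proof}

\subsection{Convergence of the iteration}

\begin{lemm}\label{bil}
For $p\in\{6,7\}$ we have
$\|B(w,w')\|_{p-1,\gamma+\gamma'}\le C\|w\|_{p,\gamma}\|w'\|_{p,\gamma'}$.
\end{lemm}

\begin{proof}
Put $\mathfrak d=\partial_\zeta+\tilde D$. By \eqref{key}, the transform of a bracket
$\{f_1,f_2\}$ is
\[
\partial_Z\tilde f_1\;\mathfrak d\tilde f_2-\mathfrak d\tilde f_1\;\partial_Z\tilde f_2 ,
\]
and the transform of $\theta\theta'$ is $m\tilde\theta\tilde\theta'$. By \eqref{alg} and
Lemma \ref{coef}, each of $\mathfrak d$ and $\partial_Z$ lowers the index $p$ by one. The
claim follows from \eqref{alg} and Proposition \ref{lin}(1), because $\Pi$ and
$\partial_Z^{-1}$ are bounded.
\end{proof}

\begin{prop}\label{nonlin}
There are $\delta_0,C_2>0$, independent of $N$, such that for $0<\delta\le\delta_0$ and small
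$\nu$, the problem \eqref{model} has a solution $w=\delta w^0+w'$ with
\[
w'|_{\tau=-T}=0,\qquad \|w'\|_{6,2\lambda}\le C_2\delta^2 .
\]
\end{prop}

\begin{proof}
Starting from $w'_0=0$, define
\begin{align*}
w'_{n+1}={}&\cS\big(\delta^2B(w^0,w^0)-\delta(\partial_\tau-L)w^0\big)\\
&+\cS\big(\delta B(w^0,w'_n)+\delta B(w'_n,w^0)+B(w'_n,w'_n)\big).
\end{align*}
By \eqref{w0} and Lemma \ref{bil} with $p=7$, the first source has norm at most
$CC_1^2\delta^2+o(1)$ in $\cX_{6,2\lambda}$. By Lemma \ref{bil} with $p=6$, the second has norm
at most
\[
C\big(C_1\delta+\|w_n'\|_{6,2\lambda}\big)\|w'_n\|_{6,2\lambda}
\]
in $\cX_{5,3\lambda}$, and differences satisfy the corresponding bound. Here we used
$e^{4\lambda\tau}\le e^{3\lambda\tau}$. By \eqref{linest}, the map $w'_n\mapsto w'_{n+1}$ is a
contraction of the ball of radius $C_2\delta^2$, for a suitable $C_2$ and small $\delta$.
\end{proof}

\section{Stability and proof of the main results}\label{s5}

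We use three standard facts about \eqref{NS}, for which see \cite{Tem}. A divergence-free
datum in $H^1_0$ has a unique local strong solution. This solution continues as long as
$\|\nabla u\|_{L^2}$ remains bounded. While it exists, it coincides with every Leray--Hopf
solution having the same datum. By uniqueness, axisymmetry is preserved.

\smallskip
\noindent\underline{\bf Proof of Theorem \ref{main}}:

\smallskip\noindent{\it Step 1. An exponentially accurate solution.}
Let $w=(V,\theta)$ be given by Proposition \ref{nonlin}, and let $\Psi$ solve \eqref{ell}.
By \eqref{pt} and Proposition \ref{lin}(1),
\begin{equation}\label{bounds}
|D^i\partial_Z^{i'}(\Psi,\theta)|\le C\delta e^{\lambda\tau}
\min\big(1,e^{-d^2(|X|-2)/\mu}\big),\qquad i+i'\le6 .
\end{equation}
By \eqref{model} and \eqref{ell}, the same bound holds for $\partial_\tau(\Psi,\theta)$ when
$i+i'\le4$.

Let $\varpi(X)$ be a smooth cutoff, equal to one for $|X|\le3$ and supported in $|X|<4$.
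Define a divergence-free field $U$ on $\Omega$ by \eqref{psi} and \eqref{scale}, with
$\bar\Gamma+\varpi\theta$ in place of $\Gamma$ and $\varpi\Psi$ in place of $\Psi$. It is
$2\pi$-periodic in $z$ because $k$ is an integer, and it equals $\bar u$ where $|X|\ge4$.

Where $|X|\le4$, the coefficients in \eqref{model} are the true ones, and $\bar\Gamma$ solves
the heat equation exactly. So the errors of $U$ in \eqref{scaled} are of two kinds. Those caused
by the cutoff are supported in $3\le|X|\le4$, and are estimated by \eqref{bounds}. The others
contain a factor $\bar\Gamma-\Gamma^b$ or $\partial_Y(\bar\Gamma-\Gamma^b)$, and are estimated by
\eqref{close}. Hence the errors $e_\Gamma,e_q$ in \eqref{axi} are bounded by
$\nu^{-C}e^{-d^2/\mu}$.

The error $e_q$ is odd in $z$. Let $F=(r\partial_z^{-1}e_q)\,e_r+r^{-1}e_\Gamma\,\eph$. Then
$\partial_tU+U\cdot\nabla U-\nu\Delta U-F$ is a meridional axisymmetric field with zero curl.
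Its axial component is odd in $z$, so it is the gradient of a periodic function. Thus $U$ solves
\eqref{NS} with the force $F$, where
\begin{equation}\label{F}
\|F\|_{L^\infty}\le\nu^{-C}e^{-d^2/\mu}.
\end{equation}

Write $U'=U_re_r+U_ze_z$ for the meridional part. From \eqref{psi}, \eqref{scale},
\eqref{bounds} and Lemma \ref{lam} we obtain $|U|+|U_\varphi/r|\le C$ and
\begin{equation}\label{grad}
\|\nabla U'\|_{L^\infty}+H^{1/2}\|\nabla U_\varphi\|_{L^\infty}
\le CH^{-1/2}\big(1+\delta\mu^{-1}e^{\lambda\tau}\big).
\end{equation}

We set $\tilde u_0^\nu=U(0)-\bar u_0$. Since $w'$ vanishes at $\tau=-T$, this field comes from
$\delta w^0$ alone, and it is smooth and compactly supported. Each physical derivative costs at
most a factor $\nu^{-1}$. By Lemma \ref{wkb},
\[
\|\tilde u_0^\nu\|_{C^N}=O\big(\nu^{-N-1}e^{-\lambda T}\big)=O(\nu^{N+1}).
\]

\smallskip\noindent{\it Step 2. The exact solution.}
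Let $u^\nu=U+v$ be the strong solution with datum $U(0)$. Let $[0,t_*)$ be the largest
subinterval of $[0,t_\nu)$ on which it exists and $\|\nabla v\|_{L^2}<\nu^2$. The meridional and
azimuthal parts of $v$ satisfy
\begin{align*}
&\partial_tv'+(U'+v')\cdot\nabla v'+v'\cdot\nabla U'
-\frac{2U_\varphi v_\varphi+v_\varphi^2}{r}\,e_r+\nabla\pi=\nu\Delta v'-F',\\
&\partial_tv_\varphi+(U'+v')\cdot\nabla v_\varphi+v'\cdot\nabla U_\varphi
+\frac{U_rv_\varphi+U_\varphi v_r+v_rv_\varphi}{r}=\nu(\Delta-r^{-2})v_\varphi-F_\varphi,
\end{align*}
with $\operatorname{div}v'=0$ and zero initial and boundary values. We use the weighted energy
\[
E=H^{-1}\|v'\|_{L^2}^2+\|v_\varphi\|_{L^2}^2 .
\]
The transport terms and the pressure do not contribute. Since $|v_r/r|\le|\nabla v|$, the cubic
terms are bounded by
\[
CH^{-1}\|\nabla v\|_{L^2}\|v\|_{L^4}^2\le CH^{-1}\|\nabla v\|_{L^2}^3
\le\tfrac\nu2\|\nabla v\|_{L^2}^2 .
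\]
The centrifugal term is bounded by $CH^{-1/2}E$, and the term $v'\cdot\nabla U_\varphi$ by
$H^{1/2}\|\nabla U_\varphi\|_{L^\infty}E$. Therefore \eqref{grad} gives
\[
\frac{dE}{dt}+\nu\|\nabla v\|_{L^2}^2
\le CH^{-1/2}\big(1+\delta\mu^{-1}e^{\lambda\tau}\big)E+H^{-1}\|F\|_{L^2}^2 .
\]
The time integral of the coefficient of $E$ is at most $CT+C_3\delta/\mu$, where $C_3$ does not
depend on $\delta$ or $N$. We require $C_3\delta\le d^2$. Gronwall's inequality and \eqref{F} yield
\begin{equation}\label{vsmall}
\int_0^{t_*}\|\nabla v\|_{L^2}^2\,dt\le\nu^{-C}e^{-d^2/\mu}.
\end{equation}
Testing the equation for $v$ with the Stokes operator applied to $v$ gives
\[
\frac d{dt}\|\nabla v\|_{L^2}^2\le C\nu^{-3}\|\nabla v\|_{L^2}^6
+C\nu^{-1}\big(\|U\|_{W^{1,\infty}}^2\|\nabla v\|_{L^2}^2+\|F\|_{L^2}^2\big).
\]
We integrate this inequality and use \eqref{vsmall} and $\|\nabla v\|_{L^2}<\nu^2$. It follows that
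$\|\nabla v\|_{L^2}^2\le\nu^{-C}e^{-d^2/\mu}$ on $[0,t_*)$. Since $\mu$ is comparable to a positive
power of $\nu$, the right side is less than $\nu^4/4$ for small $\nu$. Hence $t_*=t_\nu$, and
$u^\nu$ is a strong solution on $[0,t_\nu]$.

\smallskip\noindent{\it Step 3. The dissipation.}
By \eqref{w0} and Proposition \ref{nonlin},
\[
\theta_Z=-\delta Ae^{\varrho\tau}\sin Z+O(\delta^2)+o(1),
\]
where the constant in $O(\delta^2)$ is independent of $N$. On the set $|X|\le1/2$,
$-1\le\tau\le0$, the factor $Ae^{\varrho\tau}$ is bounded below. We now fix $\delta$ so small that
the mean of $\theta_Z^2$ in $Z$ is at least $c\delta^2$ on this set. There
$\partial_zU_\varphi=k\theta_Z/r$. Since $dx\,dt=H^{3/2}\,dY\,d\varphi\,dz\,d\tau$ and
$\nu k^2H^{1/2}=\kappa$,
\[
\nu\int_0^{t_\nu}\|\partial_zU_\varphi\|_{L^2}^2\,dt\ \ge\ 4\pi^2\kappa\,c\,d\,\delta^2H .
\]
By \eqref{vsmall}, replacing $U$ by $u^\nu$ changes the square root of the left side by
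$o(H^{1/2})$. This proves \eqref{diss}, with $c_0$ independent of $N$. \qed

\smallskip
\noindent\underline{\bf Proof of Corollary \ref{cor1}}:

The hypotheses imply (A) with $\alpha=1/2$, and $u^P(0)=\bar u_0$. Odd reflection in \eqref{heat}
shows that $0\le u^s\le1$ and $\|\partial_Y^2u^s(t)\|_{L^1}\le\|G''\|_{L^1}$. Hence
\[
\Big|\frac d{dt}\,\frac12\|u^P\|_{L^2}^2\Big|
=4\pi^2\sqrt\nu\,\Big|\int_0^{\frac1{2\sqrt\nu}}(1-2\sqrt\nu Y)\,u^s\,\partial_Y^2u^s\,dY\Big|
\le C\sqrt\nu .
\]
A Leray--Hopf solution coincides with the strong one on $[0,t_\nu]$. Its energy inequality and
\eqref{diss} give, for $t\ge t_\nu$,
\[
\tfrac12\|u^\nu(t)\|_{L^2}^2\le\tfrac12\|u^P(0)\|_{L^2}^2+C\nu^N-c_0\sqrt\nu .
\]
This proves the first inequality in \eqref{c1}, with $c=c_0/2$, if $T_0$ is small. Next,
\[
\int_\Omega(u^P-u^\nu)\cdot u^P\,dx
=\tfrac12\|u^P\|_{L^2}^2-\tfrac12\|u^\nu\|_{L^2}^2+\tfrac12\|u^P-u^\nu\|_{L^2}^2\ge c\sqrt\nu .
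\]
Since $|u^P|\le1$, the second inequality in \eqref{c1} follows. Writing the last factor in the
integral as $u^P=r\eph-(1-u^s)\,r\eph$ gives \eqref{c2}. \qed

\smallskip
\noindent\underline{\bf Proof of Corollary \ref{cor2}}:

The function $\Gamma_*^2$ vanishes at $Y=0$ and is positive somewhere in $(0,1/2)$. Its derivative
is therefore positive at some $Y_0\in(0,1/2)$. After a smooth extension of $G$, (A) holds with
$\alpha=0$, and part (1) is Theorem \ref{main}.

For part (2), let $K$ be the bound for $|\nabla\bar u|$ in Lemma \ref{lam}. The relative energy
inequality between a Leray--Hopf solution and the strong solution $\bar u$ gives
\[
\nu\int_0^t\|\nabla(u^\nu-\bar u)\|_{L^2}^2\,dt'\le C\nu^{2N}e^{2Kt}.
\]
Also $\nu\int_0^t\|\nabla\bar u\|_{L^2}^2\,dt'\le C\nu t$. We take $c_1=1/(2K)$. \qed

\section{Proof of some technical estimates}\label{s6}

In this section we write $\mathfrak u=(1-X^2)^{-1}$ for $|X|<1$, so that
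$\omega=e^{-\mathfrak u}$ and $|\partial_X^n\omega|\le C_n\mathfrak u^{2n}\omega$. Since
$m=d^2\omega+\mu$, the Fa\`a di Bruno formula gives, for $n\ge1$,
\begin{equation}\label{m}
|\partial_X^n\log m|\le C_n\mathfrak u^{2n}\frac\chi m,\qquad
\Big|\partial_X^n\frac1m\Big|\le\frac{C_n\mathfrak u^{2n}}{m}
\le\frac{C_n\mathfrak u^{2n}}{d^2\omega}.
\end{equation}

\smallskip
\noindent\underline{\bf Proof of Lemma \ref{coef}}:

Let $c$ be one of $R^n,g,h$, and let $c_*$ be the corresponding constant $R_0^n,g_0,h_0$. By
\eqref{gn}, $c$ is holomorphic and bounded on $|Y-Y_0|\le d_0$, and $c(\tau,Y_0)-c_*=o(1)$
uniformly in $\tau$. For $|\zeta|<3$,
\[
\sigma(Y)+\zeta\chi(Y)-Y_0=d\big(X\varpi_1(X)+\zeta d\,\omega(X)\big),
\]
which has modulus at most $6d$. Therefore $c^\flat-c(\tau,Y_0)$ is supported in $|X|\le5$, and its
norm in $C_X^{p+2}$ is at most $C_pd$. The same is true for $\chi$, and also for
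$(1+\zeta\chi')^{-1}-1$, because $\chi'=d\,\omega'(X)$. In all these cases \eqref{smooth} gives the
claim.

Finally, $\beta=(\mu/d)\,\partial_X\log m$ and $\chi/m\le\min(1,e^{-\mathfrak u}/\mu)$. By \eqref{m},
\[
|\partial_X^n\beta|\le C_n\,\frac\mu d\,\log^{2n+2}\frac1\mu=o(1),
\]
and we apply \eqref{smooth} once more. \qed

\smallskip
\noindent\underline{\bf Proof of Lemma \ref{flat}}:

The transform of $f$ vanishes for $|X|\ge1$. For $|X|<1$ and $|\zeta|<3$, put
$X_\zeta=X+\zeta d\,\omega(X)$. Then $|X_\zeta-X|\le Cd\,\mathfrak u^{-2}$, and hence, $d$ being small,
\[
\frac1{1-X_\zeta^2}=\mathfrak u+O(d).
\]
Thus $A^{(i)}(Y+\zeta\chi)$ extends holomorphically to $|\zeta|<3$, and each of its derivatives in $X$
is bounded by a constant times $\omega^2\mathfrak u^{C}$, with $C$ depending on $i$ and the order. By
\eqref{m}, the quotient $A^{(i)}(Y+\zeta\chi)/m$ has derivatives bounded by a constant times
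$\omega\,\mathfrak u^{C}$, uniformly in $\mu$. In particular it is smooth across $|X|=1$.

The point $Y+\zeta\chi$ stays within distance $2d$ of $Y_0$. By \eqref{rate}, each derivative in $X$ of
\[
c(Y+\zeta\chi)\,\tau^ne^{\varrho(Y+\zeta\chi)\tau}
\]
is bounded by a constant times $e^{\lambda\tau}$ for all $\tau\le0$. So \eqref{smooth} bounds
$|\tilde f\cos Z|_{p,\lambda}$ as required. On $|X|\le1$ we have
\[
|\partial_X^ne_\pm|\le(d^2/\mu)^ne^{-d^2/\mu}\le C_n ,
\]
so the same bound holds for $|e_\pm\tilde f\cos Z|_{p,\lambda}$. \qed

\end{document}
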